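\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^{n-1}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\WF}{\operatorname{WF}_A}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title[Time-dependent potentials and arbitrary boundary patches]{Determination of a bounded time-dependent potential for wave equations from an arbitrary boundary patch of a generic domain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the determination of $q\in L^\infty(Q)$ in the equation $\partial_t^2u-\Delta_xu+q(t,x)u=0$ on $Q=(0,T)\times\Omega$, where $\Omega\subset\R^n$ and $n\geq3$. The solutions vanish at $t=0$. The inputs are the initial velocity and Dirichlet data on an open set $F'\subset\partial\Omega$. The outputs are the final displacement and Neumann data on an open set $G'\subset\partial\Omega$. For a generic bounded domain of class $\mathcal C^k$, $2\leq k\leq\infty$, and for balls, we prove that these data determine every bounded potential if and only if $F'\cup G'\neq\emptyset$. The time $T>0$ is arbitrary, and the domain need not be convex.
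\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statement of the problem}
Let $\Omega$ be a bounded connected open subset of $\R^n$ with $\mathcal C^2$ boundary and outward unit normal $\nu$. Let $T>0$, $Q=(0,T)\times\Omega$, $\Sigma=(0,T)\times\partial\Omega$ and $\Box=\partial_t^2-\Delta_x$. Given open sets $F',G'\subset\partial\Omega$, put $F=(0,T)\times F'$ and $G=(0,T)\times G'$. To a real potential $q\in L^\infty(Q)$ we attach the data
\[
C_q^*(F',G')=\{(u_{|\Sigma},\partial_tu_{|t=0},\partial_\nu u_{|G},u_{|t=T}):\ u\in L^2(Q),\ \Box u+qu=0,\ u_{|t=0}=0,\ \supp u_{|\Sigma}\subset F\}.
\]
This set was introduced by Kian \cite{K1}. The traces are defined in \cite[Section 2]{K1}, where it is also shown that the first two entries determine $u$. The main theorem of \cite{K1} says that $C_q^*(F',G')$ determines $q$ when $n\geq2$ and, for some unit vector $\omega_0$,
\[
F'\supset\{\nu\cdot\omega_0\geq0\},\qquad G'\supset\{\nu\cdot\omega_0\leq0\}.
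\]
In particular $F'$ and $G'$ have to cover $\partial\Omega$. We ask how small these sets can be.

They cannot both be empty. Indeed, take $q_1=t$ and $q_2=T-t$. For a Dirichlet eigenvalue $\mu$ of $-\Delta_x$, let $y_j$ solve $y_j''+(\mu+q_j)y_j=0$ with $y_j(0)=0$, $y_j'(0)=1$. The functions $y_1(t)$ and $y_2(T-t)$ solve the same equation, and comparing their Wronskian at $0$ and at $T$ gives $y_1(T)=y_2(T)$. Expanding in eigenfunctions, we get $C_{q_1}^*(\emptyset,\emptyset)=C_{q_2}^*(\emptyset,\emptyset)$ in every domain.

The best condition one can hope for is therefore $F'\cup G'\neq\emptyset$. We prove that it is sufficient in generic domains of dimension $n\geq3$.

\subsection{Physical and mathematical interest}
The case $F'=\emptyset$ with $G'$ small describes a medium enclosed by a reflecting wall, with sensors on one small piece of the wall. Most waves are reflected many times before they are observed, and some rays may never reach the sensors.

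For time-independent coefficients, small observation sets are handled by unique continuation across timelike surfaces. This property fails for general time-dependent potentials, even smooth ones \cite{AB}, so a different mechanism is needed.

\subsection{Existing papers}
Isakov \cite{I} determined $q$ from the Cauchy data on all of $\partial Q$. The partial data theorem of \cite{K1} has a stability counterpart \cite{K3}. It has been extended to first order terms \cite{K2,KV}, unbounded potentials \cite{HK}, systems \cite{MV} and some classes of manifolds \cite{KO,LSY}. In these works the input and observation sets together cover the lateral boundary. Eskin \cite{E2} treated an arbitrary patch, for coefficients analytic in time and long observation times. For non-analytic coefficients on Lorentzian manifolds we refer to \cite{AFO,FO,ORS}. In the elliptic case, uniqueness from an arbitrary patch was obtained recently for smooth coefficients \cite{OA,CFKU}.

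Integrals over reflected rays were used for inverse problems with an inaccessible part of the boundary by Eskin \cite{E1} and by Kenig and Salo \cite{KS}; see also Ilmavirta \cite{Il}. Stefanov \cite{S} proved support theorems for the light ray transform by analytic microlocal analysis, and Mazzucchelli, Salo and Tzou \cite{MST} extended the method to general analytic transforms. Stefanov and Uhlmann \cite{SU} dealt with conjugate points by selecting one good geodesic for each covector, first for analytic metrics and then for generic ones. Our proof builds on these ideas, and on the use of multijet transversality for billiards by Petkov and Stoyanov \cite{PS}.

\subsection{Main result}
Fix an open ball $B\subset\R^n$ and $2\leq k\leq\infty$. Let $\mathcal R^k$ be the set of real $\rho\in\mathcal C^k(\overline B)$ such that $\rho>0$ on $\partial B$, $\nabla\rho\neq0$ on $\{\rho=0\}$, and
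\[
\Omega_\rho=\{x\in B:\ \rho(x)<0\}
\]
is non-empty and connected. This is an open subset of $\mathcal C^k(\overline B)$, hence a Baire space. Every $\mathcal C^k$ domain with closure in $B$ is of the form $\Omega_\rho$.

\begin{Thm}\label{t1}
Let $n\geq3$ and $2\leq k\leq\infty$. There is a dense $G_\delta$ subset $\mathcal G$ of $\mathcal R^k$ such that the following holds for $\Omega=\Omega_\rho$, $\rho\in\mathcal G$. Let $T>0$, let $F',G'$ be open subsets of $\partial\Omega$ with $F'\cup G'\neq\emptyset$, and let $q_1,q_2\in L^\infty(Q)$. If
\begin{equation}\label{data}
C_{q_1}^*(F',G')=C_{q_2}^*(F',G'),
\end{equation}
then $q_1=q_2$.
\end{Thm}

The set $\mathcal G$ does not depend on $T$, $F'$, $G'$ or the potentials. As in \cite{K1}, the potentials are merely bounded and are not assumed to agree anywhere. We also obtain uniqueness under explicit geometric conditions.

\begin{Thm}\label{t2}
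Let $n\geq3$. The conclusion of Theorem \ref{t1} holds if $\Omega$ is a ball. It also holds if $\partial\Omega$ is real-analytic and $\Omega$ satisfies the non-conjugacy condition \textup{(NC)} of Section \ref{s2}.
\end{Thm}

By the example above, the condition on $F'$ and $G'$ is optimal. We do not prove the statement for every domain, nor for $n=2$. In those remaining cases the present paper does not improve on \cite{K1}.

The proof goes as follows. The map $\partial_tu_{|t=0}\mapsto u_{|t=T}$ gives the integrals of $q_2-q_1$ over reflected light rays. An analytic singularity conormal to such a ray can be cancelled only at a zero of one particular Jacobi field. For $n\geq3$ this field has at least two components, and infinitely many rays are conormal to each spacelike covector. In a dense class of analytic domains, every such covector then has a ray on which no cancellation occurs. It follows that the support of $q_2-q_1$ has no timelike boundary, and one patch is enough to show that it is empty. Finally, compactness shows that uniqueness is a $G_\delta$ property of the domain.

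\subsection{Outline}
Section \ref{s2} reduces the data and collects facts about broken rays. In Section \ref{s3} we recover integrals over these rays, and in Section \ref{s4} we use them to exclude analytic singularities. Section \ref{s5} shows that (NC) holds for a dense set of analytic domains. In Section \ref{s6} we prove Theorems \ref{t1} and \ref{t2}, except for the ball, which is treated in the appendix.

\section{Preliminary results}\label{s2}

Throughout, $n\geq3$. We set $q=q_2-q_1$, extended by zero to $\R^{1+n}$, and $Z=\supp q$. Since $q$ is a function, $Z$ is the closure of $Z\cap(\R\times\Omega)$.

\subsection{Reduction of the data}
For $h\in L^2(\Omega)$ let $u_j^h$ solve
\[
(\Box+q_j)u_j^h=0\ \text{ in }Q,\qquad u_j^h=0\ \text{ on }\Sigma,\qquad u_j^h(0)=0,\quad\partial_tu_j^h(0)=h.
\]
It belongs to $\mathcal C([0,T];H_0^1(\Omega))\cap\mathcal C^1([0,T];L^2(\Omega))$, and $\partial_\nu u_j^h\in L^2(\Sigma)$, with continuous dependence on $h$. For an open set $\Gamma\subset\partial\Omega$ consider the condition
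\begin{equation}\label{H}
u_1^h(T)=u_2^h(T),\qquad\partial_\nu u_1^h=\partial_\nu u_2^h\ \text{ on }(0,T)\times\Gamma,\qquad\text{for all }h\in L^2(\Omega).
\end{equation}

\begin{lem}\label{l1}
If \eqref{data} holds, then $q_1,q_2$ satisfy \eqref{H} with $\Gamma=G'$, and the potentials $q_j(T-t,x)$ satisfy \eqref{H} with $\Gamma=F'$.
\end{lem}

\begin{proof}
The first claim follows by taking zero Dirichlet input. For the second, let $v_j$ solve $(\Box+q_j)v_j=0$ with $v_j=0$ on $\Sigma$, $v_j(T)=0$ and $\partial_tv_j(T)=\tilde h\in L^2(\Omega)$. Let $u_j$ be the solution with $u_j(0)=0$, initial velocity $h\in\mathcal C_0^\infty(\Omega)$ and Dirichlet value $g\in\mathcal C_0^2(F)$. Green's formula gives
\[
\int_\Omega u_j(T)\tilde h\,dx=-\int_\Omega hv_j(0)\,dx+\int_\Sigma g\,\partial_\nu v_j\,dS\,dt.
\]
By \eqref{data} the left side is independent of $j$. Hence $v_1(0)=v_2(0)$ and $\partial_\nu v_1=\partial_\nu v_2$ on $F$. It remains to reverse time.
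\end{proof}

We say that $\Omega$ has \emph{property} (U) if, for every $T>0$ and every non-empty open $\Gamma\subset\partial\Omega$, condition \eqref{H} implies $q_1=q_2$. By Lemma \ref{l1}, it suffices to prove (U) for the domains in Theorems \ref{t1} and \ref{t2}.

Assume \eqref{H}. The function $w=u_1^h-u_2^h$ solves $(\Box+q_1)w=qu_2^h$ with zero initial and Dirichlet data. Moreover $w(T)=0$ and $\partial_\nu w=0$ on $(0,T)\times\Gamma$. Green's formula, applied as in \cite[Section 6]{K1}, yields
\begin{equation}\label{id}
\int_Qq\,u_2^h\,v\,dx\,dt=0
\end{equation}
for every $v\in H^1(Q)$ such that $(\Box+q_1)v=0$, $v(T)=0$ and $\supp v_{|\Sigma}\subset(0,T)\times\Gamma$.

\subsection{Broken rays and Jacobi fields}
Suppose that $\partial\Omega$ is analytic. For $z\in\Omega\times\Sp$ let $x_z(t)$ be the unit speed billiard trajectory with position and velocity $z$ at $t=0$, and let $\gamma_z(t)=(t,x_z(t))$ be the associated \emph{broken ray}. We call them \emph{regular} if the trajectory never meets $\partial\Omega$ tangentially. We use three standard facts.
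\begin{itemize}
\item Reflections can accumulate in finite time only at a point where a line has contact of infinite order with $\partial\Omega$ (see \cite{MS} and \cite[Section 24.3]{H3}). A compact analytic hypersurface has no such point, so a regular trajectory is defined for all $t\in\R$.
\item Almost every $z$ is regular, and the billiard flow preserves the product measure $dz$ on $\Omega\times\Sp$ (see \cite[Chapter 6]{CFS}).
\item On a bounded time interval, the trajectories close to a regular one have only transversal reflections. The lines carrying the successive segments of $\gamma_z$ are related by analytic local diffeomorphisms, by the implicit function theorem.
\end{itemize}

A \emph{Jacobi field} along a trajectory $x(t)$ is the derivative $K(t)=\partial_\epsilon x_\epsilon(t)_{|\epsilon=0}$ of a family of unit speed trajectories. It is affine in $t$ on each segment, and $\dot K\perp\dot x$. Subject to this constraint, $K$ and $\dot K$ can be prescribed at any point of any closed segment. Consider a transversal reflection with incoming velocity $\theta$, and write $R=I-2\nu\otimes\nu$. Differentiating the law of reflection gives
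\begin{equation}\label{refl}
K^+=RK^-,\qquad\dot K^+=R\dot K^--2\big[(\theta\cdot\eta)\nu+(\theta\cdot\nu)\eta\big],
\end{equation}
where
\[
\eta=d\nu(Y),\qquad Y=K^--\frac{K^-\cdot\nu}{\theta\cdot\nu}\,\theta .
\]
Thus $|K|$ is continuous. Since $d\nu$ is symmetric, \eqref{refl} also shows that for any Jacobi fields $K,J$ the quantities
\begin{equation}\label{cons}
K\cdot\dot x\qquad\text{and}\qquad K\cdot\dot J-\dot K\cdot J
\end{equation}
do not depend on $t$.

For $\xi\in\Sp$ and $|c|<1$, let $\Theta(\xi,c)=\{\theta\in\Sp:\ \theta\cdot\xi=c\}$. This is a sphere of dimension $n-2\geq1$. Given $x\in\Omega$, we call $\theta\in\Theta(\xi,c)$ \emph{admissible for} $(x,\xi,c)$ if the trajectory issued from $(x,\theta)$ is regular and the Jacobi field defined by
\begin{equation}\label{J}
J(0)=0,\qquad\dot J(0)=\xi-c\theta
\end{equation}
satisfies $J(t)\neq0$ for all $t\neq0$. By \eqref{cons}, $J\perp\dot x$ at all times. Only this one field is constrained, so the trajectory may well have conjugate points. The condition in Theorem \ref{t2} is the following.

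\medskip
\noindent(NC) \emph{For all $x\in\Omega$, $\xi\in\Sp$ and $|c|<1$, the admissible directions are dense in $\Theta(\xi,c)$.}

\begin{lem}\label{l2}
If $\partial\Omega$ is analytic and \textup{(NC)} holds, then for each $T>0$ the set of $z$ with $2T$-periodic trajectory has measure zero.
\end{lem}

\begin{proof}
The flow at time $2T$ is analytic on the open set of those $z$ for which all reflections in $[0,2T]$ are transversal and $x_z(2T)\in\Omega$. If its fixed points had positive measure, it would be the identity near some $(x,\theta_0)$. Take a unit vector $\xi\perp\theta_0$ and $c=0$. For all $\theta\in\Theta(\xi,0)$ near $\theta_0$ the field \eqref{J} would vanish at $t=2T$, contrary to (NC).
\end{proof}

\section{Gaussian beams and integrals over broken rays}\label{s3}

\begin{prop}\label{p1}
Let $\partial\Omega$ be analytic, and suppose that the $2T$-periodic trajectories have measure zero. Assume \eqref{H}. Then for almost every $z\in\Omega\times\Sp$,
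\begin{equation}\label{ray1}
\int_\R q(\gamma_z(t))\,dt=0,
\end{equation}
and
\begin{equation}\label{ray2}
\int_{-\infty}^{s}q(\gamma_z(t))\,dt=0\qquad\text{for every $s\in\R$ such that }x_z(s)\in\Gamma.
\end{equation}
\end{prop}

\begin{proof}
It suffices to work in a small compact neighborhood $\mathcal K$ of a regular $z_0$, and on the time interval $I=[-T,2T]$.

We use reflected Gaussian beams (see \cite{R} and \cite[Chapter 2]{KKL}). For $z\in\mathcal K$ and large $\lambda$, this construction attaches to the $j$th segment of $\gamma_z$ a smooth function $U^j=U^j_{z,\lambda}$, supported in a small neighborhood of that segment, with the following properties.
\begin{enumerate}
\item[(a)] $\|\Box U^j\|_{L^2(I\times\Omega)}\leq C\lambda^{-1}$, and $U^j+U^{j+1}=0$ on $I\times\partial\Omega$ near the common endpoint of the two segments.
\item[(b)] $|U^j(t,x)|\leq C\lambda^{n/4}e^{-\lambda|x-x_z(t)|^2/C}+C\lambda^{-1}$ on $I\times\Omega$.
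\item[(c)] As $\lambda\to\infty$, the measure $|U^j(t,x)|^2dx$ on $\Omega$ tends to $\delta_{x_z(t)}$ if $t$ is interior to the time interval of the segment. Its mass tends to $0$ if $t$ is outside the closure of that interval.
\end{enumerate}
The constant $C$ is uniform in $z\in\mathcal K$, since the phases and amplitudes are obtained from ordinary differential equations along the segments. The construction leaves a boundary error of order $\lambda^{-N}$, with $N$ as large as we wish. We have subtracted a smooth extension of it, which accounts for the last term in (b).

Let $U=\sum_jU^j$ and $u^0(t,x)=U(t,x)-U(-t,x)$. To prove \eqref{ray1}, set
\[
V=U,\qquad v^0(t,x)=\overline{U(t,x)}-\overline{U(2T-t,x)},\qquad s(z)=T.
\]
In \eqref{ray2} the case $s\leq0$ is trivial and the case $s\geq T$ is \eqref{ray1}. So we may suppose that the $l$th segment ends on $\Gamma$ at a time $s(z)\in(0,T)$, and then we set
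\[
V=\sum_{j\leq l}U^j,\qquad v^0=\overline V.
\]
In both cases $u^0$ vanishes on $\Sigma$ and at $t=0$, while $v^0(T)=0$ and $\supp v^0_{|\Sigma}\subset(0,T)\times\Gamma$.

By (a) and (b), the functions $(\Box+q_2)u^0$ and $(\Box+q_1)v^0$ tend weakly to $0$ in $L^2(Q)$. The forward and backward solution operators with zero Cauchy and Dirichlet data map $L^2(Q)$ boundedly into $H^1(Q)$, so they are compact on $L^2(Q)$. Hence $u^0$ and $v^0$ differ by $o(1)$ in $L^2(Q)$ from exact solutions to which \eqref{id} applies. Therefore
\begin{equation}\label{lim}
\int_Qqu^0v^0\,dx\,dt\to0,\qquad z\in\mathcal K.
\end{equation}

Next we discard the terms reflected in time. For almost every $z$, the trajectory is regular, is not $2T$-periodic, and has $x_z(T)\in\Omega$. For such $z$, any two of the piecewise affine curves
\[
x_z(t),\qquad x_z(-t),\qquad x_z(2T-t)
\]
agree for only finitely many $t\in[0,T]$. Otherwise they would agree on an interval, and hence for all $t$, as they are billiard trajectories. This would give $\dot x_z(0)=0$, or $\dot x_z(T)=0$, or $2T$-periodicity. By (b) and dominated convergence in $t$, all terms of \eqref{lim} containing $U(-t,x)$ or $U(2T-t,x)$ tend to $0$. Thus $\int_QqU\overline V\to0$ for almost every $z\in\mathcal K$, and these integrals are uniformly bounded.

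Let $\varphi$ be continuous and supported in $\mathcal K$, and put
\[
m_\lambda(t,x)=\int\varphi(z)U_{z,\lambda}(t,x)\overline{V_{z,\lambda}(t,x)}\,dz .
\]
Then $\int_Qqm_\lambda\to0$. By (b) and the invariance of $dz$ under the flow, $m_\lambda$ is bounded in $L^\infty(Q)$. By (c),
\[
\int_Qfm_\lambda\,dx\,dt\to\int\varphi(z)\int_0^{s(z)}f(\gamma_z(t))\,dt\,dz
\]
for $f\in\mathcal C(\overline Q)$. Both sides are bounded by $C\|f\|_{L^1(Q)}$, so the convergence also holds for $f=q$. Since $\varphi$ is arbitrary, the proposition follows.
\end{proof}

\section{Analytic singularities of the difference of the potentials}\label{s4}

For a compactly supported $f\in L^\infty(\R^{1+n})$, the light ray transform is
\[
Lf(y,\theta)=\int_\R f(t,y+t\theta)\,dt,\qquad(y,\theta)\in\R^n\times\Sp.
\]
We identify $(y,\theta)$ with the line $\ell(t)=(t,y+t\theta)$, and a tangent vector at $\ell$ with the field $K(t)=\delta y+t\,\delta\theta$. For $t\in\R$ and $\xi\in\R^n\setminus0$, let $\Xi(t,\xi)$ be the covector $K\mapsto\xi\cdot K(t)$ at $\ell$. A covector $(\tau,\xi)$ on $\R^{1+n}$ is \emph{spacelike} if $|\tau|<|\xi|$. We need three known facts about the analytic wave front set $\WF$.

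\begin{enumerate}
\item[(W1)] Every covector of $\WF(Lf)$ at $\ell$ has the form $\Xi(t,\xi)$ with $\ell(t)\in\supp f$.
\item[(W2)] If $\xi$ is not parallel to $\theta$ and $\Xi(t,\xi)\notin\WF(Lf)$, then $\big(\ell(t),(-\theta\cdot\xi,\xi)\big)\notin\WF(f)$.
\item[(W3)] Let $\phi$ be real-analytic near $p\in\supp f$, with $d\phi(p)\neq0$. If $\phi_{|\supp f}$ has a local minimum at $p$, then $(p,d\phi(p))\in\WF(f)$.
\end{enumerate}

Fact (W1) follows from the rules for pullback and integration in \cite[Section 8.5]{H1}, and (W3) is \cite[Theorem 8.5.6]{H1}. Fact (W2) is the microlocal form of \cite[Lemma 3.1]{S}, and is a special case of the following theorem of \cite{MST}. For an analytic double fibration transform, microlocal analyticity of the transform implies that of the function at every point of the canonical relation where the Bolker condition holds. This condition means that the projection to the cotangent bundle of the space of rays is an immersion at that point, and that no other point has the same image. For $L$ the projection is
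\[
(t,y,\theta,\xi)\mapsto\big(y,\theta;\ \xi,\ t(\xi-(\xi\cdot\theta)\theta)\big),
\]
and both requirements hold when $\xi$ is not parallel to $\theta$.

\begin{prop}\label{p2}
Let $\partial\Omega$ be analytic and let \eqref{ray1} hold for almost every $z$. If there is an admissible direction for $(x_0,\xi,c)$, then
\[
\big((t_0,x_0),(-c,\xi)\big)\notin\WF(q),\qquad t_0\in\R.
\]
\end{prop}

\begin{proof}
We may assume $t_0\in[0,T]$. Let $\gamma$ be the broken ray passing through $(t_0,x_0)$ in an admissible direction $\theta$. Let $J$ be the Jacobi field with $J(t_0)=0$ and $\dot J(t_0)=\xi-c\theta$.

Consider the finitely many segments of $\gamma$ that meet $\{-1\leq t\leq T+1\}$, and denote by $\ell_j$ the lines carrying them. The index $j=0$ refers to the segment through $(t_0,x_0)$. Let $\beta_j$ be the analytic local diffeomorphism that sends a line near $\ell_0$ to the $j$th line of its broken ray. Let $\chi_j$ be a smooth cutoff, equal to $1$ near the $j$th closed segment and supported in a small neighborhood of it.

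The line $\ell_j$ leaves $\R\times\overline\Omega$ transversally at both ends of the segment. Hence $\ell_j\cap\supp(\chi_jq)$ is contained in the closed segment, and \eqref{ray1} reads
\begin{equation}\label{sum}
L(\chi_0q)=-\sum_{j\neq0}L(\chi_jq)\circ\beta_j\qquad\text{almost everywhere near }\ell_0.
\end{equation}

Suppose that $\Xi(t_0,\xi)\in\WF(L(\chi_0q))$. By \eqref{sum} and (W1), there are $j\neq0$, a time $t_1$ on the $j$th closed segment and $\xi_1\in\R^n$ such that
\begin{equation}\label{cov}
\xi\cdot K(t_0)=\xi_1\cdot K(t_1)\qquad\text{for every Jacobi field $K$ along $\gamma$}.
\end{equation}
Values at $t_1$ are taken on the $j$th segment. Choose $K$ with $K(t_1)=0$ and $\dot K(t_1)=J(t_1)$. By \eqref{cons} we have $K(t_0)\cdot\theta=0$. Then \eqref{cov} and \eqref{cons} give
\[
0=\xi\cdot K(t_0)=(K\cdot\dot J-\dot K\cdot J)(t_0)=(K\cdot\dot J-\dot K\cdot J)(t_1)=-|J(t_1)|^2.
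\]
Since $t_1\neq t_0$, this contradicts admissibility. So $\Xi(t_0,\xi)\notin\WF(L(\chi_0q))$, and (W2) concludes the proof.
\end{proof}

\section{Domains satisfying the non-conjugacy condition}\label{s5}

\begin{prop}\label{p3}
The set of real-analytic $\rho\in\mathcal R^k$ for which $\Omega_\rho$ satisfies \textup{(NC)} is dense in $\mathcal R^k$.
\end{prop}

\begin{proof}
Let $X$ be the Fr\'echet space of entire functions on $\mathbb C^n$ that are real on $\R^n$. Restriction from $X$ to $\mathcal C^k(\overline B)$ is continuous and has dense range. So it suffices to show that those $\rho\in X$ which belong to $\mathcal R^k$ and violate (NC) form a meagre subset of $X$.

\emph{Step 1: a finite configuration.} Suppose that (NC) fails for $\Omega_\rho$ at $(x,\xi,c)$. Since $n\geq3$, the sphere $\Theta(\xi,c)$ contains a circle
\[
\theta(\alpha)=c\xi+e_1\cos\alpha+e_2\sin\alpha
\]
with an open arc of non-admissible directions. Replacing $(c,e_1,e_2)$ by $(-c,-e_1,-e_2)$ reverses the trajectories. We may therefore assume that for infinitely many rational $\alpha$ admissibility fails at a positive time.

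Stop each of these trajectories at its first failure. This gives a non-empty finite list of boundary points, of one of two types.
\begin{itemize}
\item[(T)] The last point is met tangentially, and the earlier ones transversally.
\item[(C)] All points are met transversally, $J\neq0$ at the last one, and $J$ vanishes on the following closed segment. In particular $\dot J^+$ is parallel to $J^+$ at the last point.
\end{itemize}
Distinct rational numbers $\alpha$ give distinct directions, and hence distinct first points. We can thus choose successively $N=4n+2$ of these numbers, $\alpha_1,\dots,\alpha_N$, so that the first point of each list does not occur in the earlier lists.

Read the $N$ lists one after another, and let $y_1,\dots,y_m$ be their distinct points in order of first appearance. Each list contains at least one new point. We call the last new point of each list \emph{marked}, so that exactly $N$ points are marked. The numbers $\alpha_i$, the types, and the sequences of indices that form the lists make up the \emph{pattern} of the configuration. There are countably many patterns.

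\emph{Step 2: a dimension count.} Fix a pattern. Let $\mathcal J$ be the space of $2$-jets $(y,\rho(y),\nabla\rho(y),\nabla^2\rho(y))$, and let $d=\dim\mathcal J$. The law of reflection and \eqref{refl} involve only these jets. Let $\widetilde W\subset\R^{4n+1}\times\mathcal J^m$ be the set of parameters $(x,c,\xi,e_1,e_2)$, together with jets at distinct points $y_1,\dots,y_m$, such that:
\begin{itemize}
\item $\rho(y_l)=0$ and $\nabla\rho(y_l)\neq0$ for all $l$;
\item the polygonal path from $x$ through the $i$th list starts in the unit direction $\theta(\alpha_i)\in\Theta(\xi,c)$ and obeys the law of transversal reflection at each point before the last;
\item at its last point the path is tangential in type (T), while in type (C) it is transversal, $J^-\neq0$, and $\dot J^+$ is parallel to $J^+$.
\end{itemize}
Here $J$ is computed from \eqref{J} and \eqref{refl}. The set $\widetilde W$ is semialgebraic.

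Fix the parameters and the jets at $y_1,\dots,y_{l-1}$. They determine the line along which $y_l$ is first reached, its direction $\theta$, and the field $J$ on that line. Since $y_l$ lies on this line and $\rho(y_l)=0$, the jet at $y_l$ is confined to a set of dimension at most $d-n$.

If $y_l$ is marked, this bound improves to $d-n-1$. Indeed, fix also the position of $y_l$ and consider its first visit. There are three cases.
\begin{enumerate}
\item[(i)] The list continues. The next point is not new, so it is one of $y_1,\dots,y_{l-1}$. The outgoing direction $\theta^+$ is then known, and $\nabla\rho(y_l)$ must be parallel to $\theta^+-\theta\neq0$.
\item[(ii)] The list ends and has type (T). Then $\nabla\rho(y_l)\cdot\theta=0$.
\item[(iii)] The list ends and has type (C). Fix $\nabla\rho(y_l)$ too. Since $J^-\neq0$ and $J^-\perp\theta$, the tangent vector $Y$ in \eqref{refl} is not zero. So the linear map $\nabla^2\rho(y_l)\mapsto\eta=d\nu(Y)$ is onto $\nu^\perp$. Since $\theta\cdot\nu\neq0$, the affine map $\eta\mapsto\dot J^+$ is injective. Thus $\nabla^2\rho(y_l)\mapsto\dot J^+$ has rank $n-1\geq2$. The requirement that $\dot J^+$ lie on the fixed line $\R J^+$ confines $\nabla^2\rho(y_l)$ to a proper affine subspace.
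\end{enumerate}

Adding the dimensions of the successive fibres of the semialgebraic set $\widetilde W$, we get
\[
\dim\widetilde W\leq4n+1+m(d-n)-N<m(d-n).
\]
The projection $W$ of $\widetilde W$ to $\mathcal J^m$ is semialgebraic, and so it is a finite union of submanifolds of codimension greater than $mn$.

\emph{Step 3: transversality.} Let $X_W$ be the set of $\rho\in X$ whose $2$-jets at some $m$ distinct points form an element of $W$. Since $W$ is $\sigma$-compact, $X_W$ is a countable union of closed sets.

Let $\mathcal P$ be the space of real polynomials of degree at most $D$, where $D$ is so large that $2$-jets can be prescribed at any $m$ distinct points. For fixed $\rho\in X$, the map
\[
(y_1,\dots,y_m,P)\mapsto\big(j^2(\rho+P)(y_l)\big)_{1\leq l\leq m}
\]
is a submersion on the set where the $y_l$ are distinct. The preimage of $W$ therefore has dimension less than $\dim\mathcal P$, and its projection to $\mathcal P$ has measure zero. Hence $\rho+P\notin X_W$ for almost every $P\in\mathcal P$.

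Thus $X_W$ has empty interior and is meagre. By Step 1, every $\rho$ that violates (NC) lies in one of countably many sets $X_W$.
\end{proof}

\section{Uniqueness results}\label{s6}

\subsection{Analytic domains}\label{s61}
Let $\partial\Omega$ be analytic and assume (NC). We prove (U). Assume \eqref{H} with $\Gamma\neq\emptyset$, and suppose that $Z\neq\emptyset$. By Lemma \ref{l2} and Propositions \ref{p1} and \ref{p2},
\begin{equation}\label{nosp}
\WF(q)\text{ contains no spacelike covector over }\R\times\Omega.
\end{equation}

\emph{Step 1: the lower boundary of $Z$.} Let $\overline B(x,r)\subset\Omega$, and suppose that $Z$ does not meet $(t-r,t+r)\times\{x\}$. We claim that $Z$ does not meet $\{(s,y):|s-t|+|y-x|<r\}$. If it did, then for $\kappa<1$ close to $1$ and small $\epsilon>0$ the function
\[
\phi(s,y)=|y-x|+\kappa\sqrt{\epsilon^2+(s-t)^2}
\]
would have minimum less than $\kappa r$ on $Z$. At a minimum point we have $|y-x|<r$ and $|s-t|<r$, so $y\neq x$. There $\phi$ is analytic and $d\phi$ is spacelike. This contradicts (W3) and \eqref{nosp}.

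For $x\in\Omega$ put $\sigma(x)=\inf\{t:(t,x)\in Z\}\in[0,T]\cup\{\infty\}$. The claim gives
\[
\sigma(y)\geq\sigma(x)-|x-y|\qquad\text{whenever }|x-y|<\operatorname{dist}(x,\partial\Omega).
\]
Since $\Omega$ is connected and $Z\neq\emptyset$, the function $\sigma$ is finite and locally $1$-Lipschitz. It extends continuously to $\overline\Omega$. Its graph is contained in $Z$, and $Z\subset\{t\geq\sigma(x)\}$. Also, $t-\sigma(x(t))$ is nondecreasing along every regular trajectory.

\emph{Step 2: use of the patch.} Fix $x_0\in\Gamma$. For $M$ large, the minimum of $\sigma(x)+M|x-x_0|^2$ on $\partial\Omega$ is attained at some $x_1\in\Gamma$. Let $p_1=(\sigma(x_1),x_1)\in Z$. Near $x_1$, let $\pi$ be the nearest point projection to $\partial\Omega$, and let $\delta$ be the signed distance to $\partial\Omega$, positive in $\Omega$. The function
\[
\phi(t,x)=t+M|\pi(x)-x_0|^2+2\delta(x)
\]
is analytic near $p_1$. Since $\sigma(x)\geq\sigma(\pi(x))-\delta(x)$, we have
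\begin{equation}\label{bar}
\phi(t,x)\geq\phi(p_1)+\delta(x)\qquad\text{if $x\in\overline\Omega$ is near $x_1$ and }t\geq\sigma(x).
\end{equation}
In particular $\phi_{|Z}$ has a local minimum at $p_1$. Moreover $d\phi(p_1)=(1,\xi'-2\nu)$ with $\xi'$ tangent to $\partial\Omega$, so this covector is spacelike.

Choose a unit tangent vector $e\perp\xi'$ and set $\theta=\frac12\nu+\frac{\sqrt3}2e$. The line $\ell$ through $p_1$ with direction $(1,\theta)$ is annihilated by $d\phi(p_1)$, and it leaves $\R\times\Omega$ transversally at $p_1$. At the point $p_1-s(1,\theta)$ we have
\[
\phi=\phi(p_1)+O(s^2),\qquad\delta=s/2+O(s^2).
\]
By \eqref{bar}, this point lies in $\{t<\sigma(x)\}$ for small $s>0$. Fix such an $s$.

Every line near $\ell$ also lies in $\{t<\sigma(x)\}$ at time $\sigma(x_1)-s$. By the monotonicity in Step 1, its broken ray, if regular, does not meet $Z$ before that time. It then reaches the boundary at a point of $\Gamma$. Let $\chi$ be a cutoff equal to $1$ near the segment from $p_1-s(1,\theta)$ to $p_1$ and supported close to it. Then \eqref{ray2} gives $L(\chi q)=0$ almost everywhere near $\ell$.

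By (W2), $(p_1,d\phi(p_1))\notin\WF(q)$, which contradicts (W3). Hence $q=0$. This proves (U), and with it the second assertion of Theorem \ref{t2}.

\subsection{Proof of Theorem \ref{t1}}
Let $\mathcal G$ be the set of $\rho\in\mathcal R^k$ such that $\Omega_\rho$ has property (U). It is dense by Proposition \ref{p3} and Subsection \ref{s61}. We show that it is a $G_\delta$ set.

Let $m\geq1$ be an integer, and let $D\subset B$ be an open ball with rational center and radius. Let $\mathcal B_{m,D}$ be the set of $\rho\in\mathcal R^k$ for which there are $T\in[1/m,m]$ and potentials $q_1,q_2$ on $(0,T)\times\Omega_\rho$ that satisfy \eqref{H} with $\Gamma=D\cap\partial\Omega_\rho$, and whose extensions by zero satisfy
\begin{equation}\label{bd}
\|q_j\|_{L^\infty}\leq m,\qquad\|q_1-q_2\|_{H^{-1}(\R^{1+n})}\geq1/m.
\end{equation}
The set $\mathcal R_D=\{\rho\in\mathcal R^k:D\cap\partial\Omega_\rho\neq\emptyset\}$ is open, hence $F_\sigma$, and
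\[
\mathcal R^k\setminus\mathcal G=\bigcup_{m,D}(\mathcal B_{m,D}\cap\mathcal R_D).
\]
It is therefore enough to show that $\mathcal B_{m,D}$ is closed in $\mathcal R^k$.

Extend the solutions $u_j^h$ by zero outside the domain. By Green's formula, the Neumann condition in \eqref{H} is equivalent to
\begin{equation}\label{weak}
(\Box+q_1)u_1^h=(\Box+q_2)u_2^h\qquad\text{in }\mathcal D'((0,T)\times D).
\end{equation}

Let $\rho_l\in\mathcal B_{m,D}$ converge to $\rho\in\mathcal R^k$, with associated times $T_l$ and potentials $q_{j,l}$. Along a subsequence, $T_l\to T$ and $q_{j,l}\to q_j$ weakly-$*$ in $L^\infty(\R^{1+n})$. The limits are supported in $[0,T]\times\overline{\Omega_\rho}$. The supports are uniformly bounded, so the convergence is strong in $H^{-1}$ and \eqref{bd} persists.

Fix $h\in\mathcal C_0^\infty(\Omega_\rho)$. For large $l$ it is supported in $\Omega_{\rho_l}$. Let $u_{j,l}^h$ be the corresponding solutions, continued up to time $m+1$. By the energy estimate they are bounded in
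\[
L^\infty(0,m+1;H_0^1(B))\cap W^{1,\infty}(0,m+1;L^2(B)).
\]
A subsequence converges weakly-$*$ in this space and strongly in $\mathcal C([0,m+1];L^2(B))$. Consequently the products $q_{j,l}u_{j,l}^h$ converge in the sense of distributions to the product of the limits.

The limit of $u_{j,l}^h$ vanishes outside $\overline{\Omega_\rho}$, so it takes values in $H_0^1(\Omega_\rho)$. It solves the equation with potential $q_j$ and initial data $(0,h)$. By uniqueness of weak solutions it equals $u_j^h$. Both the identity $u_{1,l}^h(T_l)=u_{2,l}^h(T_l)$ and \eqref{weak} pass to the limit. Thus \eqref{H} holds for $h\in\mathcal C_0^\infty(\Omega_\rho)$, and by density for all $h\in L^2(\Omega_\rho)$.

So $\rho\in\mathcal B_{m,D}$, and $\mathcal G$ is a dense $G_\delta$ set. Together with Lemma \ref{l1}, this proves Theorem \ref{t1}.\qed

\section*{Appendix}

We prove (U) for the unit ball $\Omega$, which completes the proof of Theorem \ref{t2} after a translation and a scaling. Every trajectory through an interior point is regular, and its chords all have the same distance $d$ from the origin. If it is $2T$-periodic, then $T/\sqrt{1-d^2}$ is an integer. Such trajectories have measure zero, so Propositions \ref{p1} and \ref{p2} apply.

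\subsection*{Admissible directions in the ball}

\begin{lem}\label{l3}
Let $0<|x|<1$, let $\xi\in\Sp$ not be parallel to $x$, and let $0<|c|<1$. Then there is an admissible direction for $(x,\xi,c)$.
\end{lem}

\begin{proof}
Write $x=r\hat x$ with $r=|x|$, and $\theta=\hat x\cos\alpha+e\sin\alpha$, where $e\perp\hat x$ is a unit vector. As $\theta$ runs through $\Theta(\xi,c)$, the angle $\alpha$ takes all values in some open subinterval of $(0,\pi)$.

The trajectory has the form $a(t,\alpha)\hat x+b(t,\alpha)e$. On its $j$th chord,
\[
a\sin\alpha_j-b\cos\alpha_j=r\sin\alpha,\qquad\alpha_j=\alpha+2j\arccos(r\sin\alpha).\tag{$*$}
\]
The variation $\delta\theta=\xi-c\theta$ corresponds to variations $\delta\alpha$ and $\delta e\perp\hat x,e$, and
\[
J=(\partial_\alpha a\,\hat x+\partial_\alpha b\,e)\,\delta\alpha+b\,\delta e.
\]
We have $\delta\alpha=0$ only if $\hat x\cdot\xi=c\cos\alpha$. We have $\delta e=0$ only if $\theta$ lies in the plane spanned by $x$ and $\xi$. These conditions exclude finitely many values of $\alpha$.

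For the remaining values, a zero of $J$ on the $j$th chord forces $b=\partial_\alpha a=\partial_\alpha b=0$. Then $(*)$ and its derivative in $\alpha$ show that $\alpha$ is a critical point of $\sin\alpha_j/\sin\alpha$. This function is analytic on $(0,\pi)$, with limits $(-1)^j(1-2jr)$ at $0$ and $(-1)^j(1+2jr)$ at $\pi$. For $j\neq0$ it is not constant, so its critical points are isolated. On the chord $j=0$, the field $J$ vanishes only at $t=0$. Hence only countably many values of $\alpha$ are excluded.
\end{proof}

\subsection*{Uniqueness in the ball}
Assume \eqref{H} with $\Gamma\neq\emptyset$, and suppose that $Z\neq\emptyset$. Let $Z'$ be the projection of $Z$ to $\R^n$.

We first show that $Z'\cap\Omega$ is invariant under rotations. Suppose that a closed ball of positive radius and center $x_*$ meets $Z'$ in exactly one point $x$, lying on its boundary. Suppose also that $x\in\Omega\setminus\{0\}$ and that $x-x_*$ is not parallel to $x$. As $\epsilon\to0^+$, the minimum points $(t,y)$ of $\epsilon t+|y-x_*|$ on $Z$ satisfy $y\to x$. The differential there is $(\epsilon,\xi)$, where $\xi$ is a unit vector not parallel to $y$. This contradicts (W3), Proposition \ref{p2} and Lemma \ref{l3}.

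So all exterior normals of $Z'$ in $\Omega$ annihilate the generators of rotations. By Bony's theorem \cite[Theorem 8.5.11]{H1}, a closed set is invariant under the flow of any Lipschitz vector field that its exterior normals annihilate. This gives the invariance.

Next fix $x_0\in\Gamma$, $t\in\R$, and a light ray tangent to $\R\times\partial\Omega$ at $(t,x_0)$. Each nearby line either misses $\R\times\Omega$ or crosses it along a chord with both ends in $\R\times\Gamma$. Applying \eqref{ray2} at the two ends gives $Lq=0$ for almost all of these lines. By (W2), and (W3) with $\phi=-|x|^2$, we get $(t,x_0)\notin Z$. Hence $x_0\notin Z'$. By the rotation invariance, $Z'$ is a compact subset of $\Omega$.

Finally, let $\tau$ be the minimum of $t+|x-x_0|$ on $Z$, attained at $p$. Let $\ell$ be the light ray through $p$ and $(\tau,x_0)$. It enters $\R\times\Omega$ at a point $(s,y)$ with $s=\tau-|y-x_0|$. For $(t,x)\in Z$, the boundary point $y$ is not on the segment $[x,x_0]$, and so
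\[
t+|x-y|>t+|x-x_0|-|y-x_0|\geq s.
\]
By compactness, the inequality $t+|x-y|>s$ on $Z$ persists for the entry points $(s,y)$ of all lines in a small connected open neighborhood of $\ell$. It also holds for their translates towards the past. The broken rays containing these lines therefore do not meet $Z$ before the entry point. Since the lines exit through $\R\times\Gamma$, \eqref{ray2} gives $Lq=0$ on this connected open family.

Stefanov's support theorem \cite[Theorem 2.1]{S} states that if $f$ has compact support, $Lf=0$ on a connected open family of light rays, and one of these rays misses $\supp f$, then all of them do. The translates of $\ell$ far in the past miss $Z$, while $\ell$ contains $p\in Z$. This contradiction proves (U) for the ball.\qed

\end{document}
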